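\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\mean}[2]{\langle#1\rangle_{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{H\"older exponents of $p$-harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-Laplace system, $p$-harmonic maps, H\"older exponent, eigenmaps}
\subjclass[2020]{35B65, 35J47, 35J92, 58E20, 51E20}

\begin{abstract}
We prove that for $p\ge2$ the gradient of every $p$-harmonic map
$u:\R^n\to\R^N$ is H\"older continuous with exponent $c(n)\,p^{-Cn}$.
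The classical proofs give exponents that are exponentially small in a power
of $p$. Combined with the examples of Balci, Behn, Diening and Storn, our
bound shows that the optimal exponent decays polynomially in $p$ in every
dimension. We also realize these examples with $O(n^{3/2})$ components
instead of $O(n^2/\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we bound the H\"older exponent of the gradient of vectorial
$p$-harmonic functions from below. The bound is polynomial in $p$ and does not
depend on the number of components.

Let $p\in(1,\infty)$ and $n\ge2$. A map $u$ from an open subset of $\R^n$ to
$\R^N$ is $p$-harmonic if it belongs to $W^{1,p}_{\mathrm{loc}}$ and solves
\begin{equation}\label{eq:plap}
  \dv\big(\abs{\nabla u}^{p-2}\nabla u\big)=0
\end{equation}
weakly, where $\abs{\nabla u}$ is the Frobenius norm. Such maps are locally
$C^{1,\alpha}$ for some $\alpha>0$, see \cite{Uhl77} for $p\ge2$ and
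\cite{AF89} for $p<2$. Let $\alpha(n,p)$ be the supremum of those
$\alpha\in(0,1]$ for which this holds for all $p$-harmonic maps in $n$
variables and all $N$. The following is known about the size of the exponent.

\begin{enumerate}[label=(A\arabic*),itemsep=0.5em]
\item For $n=2$ and $N=1$ the optimal exponent is explicit and tends to
  $\frac13$ as $p\to\infty$, see \cite{IM89}.
\item For $n\ge3$ and $N=1$ there is recent progress for $p$ near $2$
  \cite{LL26,Sharp26}, for large $p$ \cite{MWZ26} and for $p=\infty$
  \cite{OAI26}. These results concern the scalar equation.
\item Maps are less regular than scalar functions. Balci, Behn, Diening and
  Storn \cite{BBDS25} showed that $u(x)=\abs x^{\gamma-2}h(x)$ is
  $p$-harmonic if $h:\R^n\to\R^N$ is a harmonic quadratic form with
  $\abs{h(x)}=\abs x^2$ and $\gamma$ is the larger root of
  \begin{equation}\label{eq:gamma}
    (p-1)\gamma^2+(n-p)\gamma-2n=0.
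  \end{equation}
  Their planar example gives $\alpha(n,p)\le3/p$.
\item Lower bounds for maps come from Uhlenbeck's proof and its variants.
  These apply De Giorgi's or Moser's iteration to an operator with
  ellipticity ratio up to $p-1$ for $p\ge2$. The resulting exponents are
  exponentially small in a power of $p$. We know of no better bound for maps
  in dimension $n\ge3$.
\end{enumerate}

Thus it was not known whether, in a fixed dimension, there are $p$-harmonic
maps whose exponent is exponentially smaller than in (A3). We show that there
are none. We also reduce the number of components needed in (A3). With $C$ an
absolute constant, our results are as follows.

\begin{enumerate}[label=(B\arabic*),itemsep=0.5em]
\item For all $p\in(1,\infty)$, $n\ge 2$ and $N\ge1$, every $p$-harmonic map
  satisfies
  \[
    \osc_{B_r}\nabla u\le3\Big(\frac rR\Big)^{\alpha}\sup_{B_R}\abs{\nabla u}
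    \qquad\text{with}\quad \alpha=c(n)\,(pp')^{-Cn}.
  \]
\item In particular, for $p\ge2$,
  \[
    c(n)\,p^{-Cn}\le\alpha(n,p)\le 3/p.
  \]
  So $\log(1/\alpha(n,p))$ is comparable to $\log p$ as $p\to\infty$.
\item For every $n\ge2$ there is a form $h$ as in (A3) with $N\le6n^{3/2}$.
\item The exponent $\frac32$ is optimal among forms on $\mathbb C^{n/2}$ that
  are invariant under multiplication by $i$.
\end{enumerate}

We do not determine $\alpha(n,p)$ itself. Whether the upper bound in (B2) has
the correct power of $p$ for $n\ge3$ remains open.

We now describe the idea behind (B1). Suppose that $p\ge2$ and
$\abs{\nabla u}\le1$. Uhlenbeck observed that $\phi=1-\abs{\nabla u}^p$ is a
supersolution for an operator $\dv(b(\nabla u)\nabla\,\cdot\,)$. Her argument
uses the weak Harnack inequality to show that either $\sup\abs{\nabla u}$
decreases on a smaller ball, or $u$ is almost affine. Harnack constants on
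concentric balls with a fixed ratio of radii are exponentially large even for
constant coefficients, as the solution $e^{\sqrt{p-1}\,x_2}\cos x_1$ of
$(p-1)\partial_1^2w+\partial_2^2w=0$ shows. For constant coefficients one
avoids this by averaging over suitable ellipsoids. However, $b(\nabla u)$ is
not known to be almost constant before the regularity is proved.

We keep Uhlenbeck's alternative and resolve this circularity with a cutoff in
the variable $\nabla u$. On the set $\{\phi<\tau\}$ the Hessian of $u$ has
$L^2$ norm of order $\sqrt\tau$. Hence we can cut off all values of $\nabla u$
away from one matrix $Q$ at small cost. What remains is almost a subsolution
for the constant matrix $b(Q)$. This gives a three-ball inequality with a
polynomial constant. We apply it outwards, one scale at a time, starting from
a point where $\abs{\nabla u}$ is almost maximal. Localization in the gradient
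variable is a familiar tool for scalar degenerate problems, see
\cite{DSS10,Moo20}.

The forms $h$ in (A3) are known as quadratic eigenmaps between spheres
\cite{Tot02}. In \cite{BBDS25} they are built from real sums of squares
formulas, which leads to $N=O(n^2/\log n)$. Hrube\v s \cite{Hru24} found such
formulas of length $O(n^{1.62})$, but their coefficients are complex. Our
construction avoids sums of squares formulas and uses the elliptic quadric in
$\F_q^4$, where $q$ is a power of two. It gives for example the following
pairs.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
$n$ & $8$ & $128$ & $512$ & $2048$ & $2q^2$ & any $n$\\ \hline
$N$ & $5$ & $455$ & $3855$ & $31775$ & $(q-1)(q^2+1)$ &
$\lfloor 6n^{3/2}\rfloor$\\ \hline
\end{tabular}
\end{center}

Section~\ref{sec:reg} contains the proofs of (B1) and (B2).
Section~\ref{sec:ex} is independent of it and contains the proofs of (B3)
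and~(B4).

\section{Regularity of $p$-harmonic maps}\label{sec:reg}

\subsection{The general estimate}

As in \cite{BBDS25}, points and values of maps are row vectors, and
$\nabla u\in\R^{n\times N}$. We write $A(P)=\abs P^{p-2}P$. The mean of $f$
over a set $U$ is $\mean fU$, and $\osc_Uf=\sup_{y,y'\in U}\abs{f(y)-f(y')}$.
Balls are centered at the origin unless a center is given. We put
\[
  \Lambda=pp'=p+p'\ge4,\qquad\text{so that}\quad
  \Lambda^{-1}\le p-1\le\Lambda.
\]
The letter $C$ denotes absolute constants, and $c$ denotes constants that
depend only on $n$. The letter $\Theta$ denotes a factor $\ge1$ of the form
$c\Lambda^{Cn}$. All three may change from line to line. They never depend on
$N$ or $u$.

\begin{theorem}\label{thm:main}
Let $p\in(1,\infty)$ and $n\ge2$. There is an exponent $\alpha=1/\Theta$ such
that every $p$-harmonic map $u:B_R\to\R^N$ satisfies
\[
  \osc_{B_r}\nabla u\le3\Big(\frac rR\Big)^\alpha\sup_{B_R}\abs{\nabla u}
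  \qquad\text{for }0<r\le R.
\]
\end{theorem}

This is (B1). It gives the lower bound in (B2), since $\Lambda\le2p$ for
$p\ge2$. For the upper bound let $p>2$ and take the example of (A3) with $n=2$
and $h=(x_1^2-x_2^2,2x_1x_2)$. By \eqref{eq:gamma}, its gradient is
homogeneous of degree $a\in(0,1)$, where $(p-1)a^2+pa=3$. Thus $a\le3/p$. The
map remains $p$-harmonic when we add variables on which it does not depend.

The proof of Theorem~\ref{thm:main} uses two known facts. First, $\nabla u$ is
continuous, and $u$ is smooth where $\nabla u\ne0$. This follows from
\cite{Uhl77,AF89} and Schauder theory. Second, we use the weak Harnack
inequality \cite[Theorem~8.18]{GT01} for a fixed ellipticity ratio. If $a(x)$
is symmetric with $\frac12I\le a\le\frac32I$, and $w\ge0$ satisfies
$-\dv(a\nabla w)\ge0$ in $B_{4r}$, then
\begin{equation}\label{eq:harnack}
  \mean w{B_{2r}}\le c\inf_{B_r}w.
\end{equation}

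We record how the nonlinearity depends on $p$.

\begin{lemma}\label{lem:alg}
Let $\abs P\le1$ and $1-\Lambda^{-1}\le\abs Q\le1$. Then
\begin{align}
  (A(P)-A(Q)):(P-Q)&\ge C^{-1}\Lambda^{-2}\abs{P-Q}^2,\label{eq:a1}\\
  \abs{A(P)-A(Q)}&\le C\Lambda\abs{P-Q},\label{eq:a2}\\
  \abs{A(P)-A(Q)-DA(Q)(P-Q)}&\le C\Lambda^2\abs{P-Q}^2.\label{eq:a3}
\end{align}
\end{lemma}

\begin{proof}
On the shell $1-2\Lambda^{-1}\le\abs P\le1$ we have
$\frac1{16}\le\abs P^{p-2}\le2$. There $DA$ is symmetric with eigenvalues in
$[\frac1{16\Lambda},2\Lambda]$, and $\abs{D^2A}\le C\Lambda^2$. If
$\abs{P-Q}\le\Lambda^{-1}$, the segment from $Q$ to $P$ lies in the shell and
all three claims follow.

Otherwise \eqref{eq:a2} and \eqref{eq:a3} follow from $\abs{A(P)}\le1$ and
$\abs{A(Q)}\le1$. Let $P_1$ be the point of the segment at distance
$\Lambda^{-1}$ from $Q$. Since $A$ is monotone, the left side of
\eqref{eq:a1} is at least
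\[
  (A(P_1)-A(Q)):(P-Q)\ge\frac{\abs{P-Q}}{16\Lambda^2}
  \ge\frac{\abs{P-Q}^2}{32\Lambda^2}.\qedhere
\]
\end{proof}

Suppose that $\abs{\nabla u}\le1$ on $B_{2\rho}$ and that $\ell$ is affine
with $1-\Lambda^{-1}\le\abs{\nabla\ell}\le1$. Test \eqref{eq:plap} with
$\eta^2(u-\ell)$ for a cutoff function $\eta$. By \eqref{eq:a1} and
\eqref{eq:a2} we obtain
\begin{equation}\label{eq:cacc}
  \mean{\abs{\nabla u-\nabla\ell}^2}{B_\rho}^{1/2}
  \le c\Lambda^3\rho^{-1}\mean{\abs{u-\ell}^2}{B_{2\rho}}^{1/2}.
\end{equation}

Next we recall Uhlenbeck's differential inequality. For $P\ne0$ let
\[
  b(P)=I+(p-2)\frac{PP^T}{\abs P^2}\in\R^{n\times n}.
\]
Then $\Lambda^{-1}I\le b(P)\le\Lambda I$. If $\abs Q=1$, then
$\abs{P/\abs P-Q}\le2\abs{P-Q}$, and so
\begin{equation}\label{eq:b}
  \abs{b(P)-b(Q)}\le4\Lambda\abs{P-Q}.
\end{equation}

\begin{lemma}\label{lem:bochner}
Let $u$ be $p$-harmonic with $\abs{\nabla u}\le1$. Put
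$\phi=1-\abs{\nabla u}^p$ and $b=b(\nabla u)$. On the open set
$\{\phi<\frac12\}$ we have
\begin{equation}\label{eq:super}
  -\dv(b\nabla\phi)\ge\frac1{2\Lambda}\abs{\nabla^2u}^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\abs{\nabla u}$. Differentiate \eqref{eq:plap} with respect to $x_k$,
multiply by $\partial_ku$ and sum over $k$. This gives
\[
  \dv(b\nabla v^p)=p\,v^{p-2}\big(\abs{\nabla^2u}^2+(p-2)\abs{\nabla v}^2\big).
\]
Now use $\abs{\nabla v}\le\abs{\nabla^2u}$, $v^{p-2}\ge v^p>\frac12$ and
$\min\{1,p-1\}\ge\Lambda^{-1}$.
\end{proof}

We keep the notation $\phi$ and $b$. For every $Q$ with $\abs Q=1$ we have
\begin{equation}\label{eq:phi}
  0\le1-\abs{\nabla u}\le\phi\le p\,\abs{\nabla u-Q}.
\end{equation}

\subsection{Almost affine maps}

The next lemma is the classical excess decay for almost affine solutions. We
give a proof because we need the size of the constants.

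\begin{lemma}\label{lem:flat}
Let $u$ be $p$-harmonic with $\abs{\nabla u}\le1$ on $B_4$. Let $\abs Q=1$ and
$\epsilon=\mean{\abs{\nabla u-Q}^2}{B_4}^{1/2}$. If $\epsilon\le1/\Theta$ for
a suitable $\Theta$, then for all $y,y'\in B_2$
\[
  \abs{\nabla u(y)-Q}\le\Theta\epsilon,\qquad
  \abs{\nabla u(y)-\nabla u(y')}\le\Theta\epsilon\,\abs{y-y'}^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix a point of $B_2$ and move it to the origin. From now on we work in $B_1$.
Put
\[
  Q_s=\mean{\nabla u}{B_s},\qquad
  e(s)=\mean{\abs{\nabla u-Q_s}^2}{B_s}^{1/2}.
\]
We claim that there is $K=\Theta\epsilon$ with
\begin{equation}\label{eq:decay}
  e(s)\le Ks^{1/2}\qquad\text{for all }s=2^{-j},\ j\ge0.
\end{equation}
Summing over dyadic radii then gives $\abs{\nabla u(0)-Q}\le cK$ and
$\mean{\abs{\nabla u-\nabla u(0)}}{B_s}\le cKs^{1/2}$ for $s\le1$. The lemma
follows by comparing overlapping balls around $y$ and $y'$.

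We first rewrite the equation. Let $w(x)=u(x)-xQ-w_0$, where the constant
$w_0$ makes $\mean w{B_1}=0$. Let $\mathbb A=DA(Q)$ and
\[
  G(P)=A(P)-A(Q)-\mathbb A(P-Q).
\]
Then $\dv(\mathbb A\nabla w+G(\nabla u))=0$. Take
$\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. On $\R^n$ we have
\[
  -\dv\big(\mathbb A\nabla(\eta w)\big)=\dv F+F_0,
\]
where
\[
  F=\eta\,G(\nabla u)-\mathbb A(\nabla\eta\otimes w),\qquad
  F_0=-(\nabla\eta)^T\big(\mathbb A\nabla w+G(\nabla u)\big).
\]
On $B_{1/2}$ we have $F=G(\nabla u)$ and $F_0=0$. By \eqref{eq:a3} and
Poincar\'e's inequality, $\norm F_1+\norm{F_0}_1\le\Theta\epsilon$.

Let a subscript $t$ denote convolution with a radial mollifier supported in
$B_t$. The symbol of the operator is
$S(\xi)=\abs\xi^2I+(p-2)(\xi Q)^T(\xi Q)$. It satisfies
$S(\xi)\ge\Lambda^{-1}\abs\xi^2I$, and the derivatives of $S^{-1}$ of order
$j\le n+2$ have operator norm at most $\Theta\abs\xi^{-2-j}$. Taking Fourier
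transforms, we get
\[
  \nabla^2(\eta w)_t=k_t*F+k_t'*F_0.
\]
The symbols of $k_t$ and $k_t'$ are homogeneous of degree $1$ and $0$,
respectively, times the transform of the mollifier. A dyadic decomposition in
$\xi$ and $n+2$ integrations by parts give
\begin{equation}\label{eq:kernel}
  \abs{k_t(x)}\le\frac{\Theta}{(t+\abs x)^{n+1}},\qquad
  \int k_t\,dx=0,\qquad
  \abs{k_t'(x)}\le\frac{\Theta}{(t+\abs x)^{n}}.
\end{equation}
These are bounds for operator norms, so they do not depend on $N$.

We prove \eqref{eq:decay} by induction. It holds for $s\ge\frac18$ if
$K\ge c\epsilon$. Let $\rho\le\frac1{16}$ be dyadic and assume
\eqref{eq:decay} for all $s\ge2\rho$. Put $P'=Q_{4\rho}$. Then
\[
  \abs{P'-Q}\le cK,\qquad
  \mean{\abs{\nabla u-P'}^2}{B_s}^{1/2}\le cKs^{1/2}
  \quad\text{for }4\rho\le s\le1.
\]
We may assume $cK\le\Lambda^{-1}$. Apply \eqref{eq:a3} at $P'$ and use the
bound for $D^2A$ on the shell. For $\abs P\le1$ this gives
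\[
  \abs{G(P)-G(P')}\le C\Lambda^2\big(\abs{P-P'}+\abs{P'-Q}\big)\abs{P-P'}.
\]
Hence
\begin{equation}\label{eq:G}
  \mean{\abs{G(\nabla u)-G(P')}}{B_s}\le\Theta K^2s^{1/2}
  \quad\text{for }4\rho\le s\le1,\qquad \abs{G(P')}\le\Theta K^2.
\end{equation}

Let $t=\rho/(L\Lambda^3)$, where $L\ge1$ will depend only on $n$. Note that
$(\rho/t)^{n+1}\le\Theta$. Let $y\in B_{2\rho}$. Since $k_t$ has integral
zero, we may replace $F$ by $F-G(P')$ in $k_t*F(y)$. Split the integral into
$B_{4\rho}$, the dyadic annuli up to radius $\frac12$, and the complement of
$B_{1/2}$. By \eqref{eq:kernel} and \eqref{eq:G},
\[
  \abs{\nabla^2u_t(y)}\le\Theta\big(\epsilon+K^2\rho^{-1/2}\big).
\]
Let $\ell$ be the affine Taylor polynomial of $u_t$ at the origin. Then
$\abs{\nabla\ell}\le1$ and
\[
  \abs{\nabla\ell-Q}\le c(\rho/t)^{n/2}e(4\rho)+cK\le\Theta K.
\]
So \eqref{eq:cacc} applies if $\Theta K\le\Lambda^{-1}$. Mollification
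preserves affine maps, and therefore
$\mean{\abs{u-u_t}^2}{B_{2\rho}}^{1/2}\le ct\,e(4\rho)$. Altogether,
\[
  e(\rho)\le c\Lambda^3\frac t\rho\,e(4\rho)  +\Theta\big(\rho\epsilon+K^2\rho^{1/2}\big)
  \le\Big(\frac cLK+\Theta\epsilon+\Theta K^2\Big)\rho^{1/2}.
\]
Here $c$ does not depend on $L$, and $\Theta$ does not depend on $K$. First
choose $L$ with $c/L\le\frac13$. Then choose $K=3\Theta\epsilon$. Finally,
require $\epsilon$ to be so small that $\Theta K\le\frac13$ and the two
smallness conditions on $K$ above hold. This requirement has the form
$\epsilon\le1/\Theta$, and it gives \eqref{eq:decay} for $s=\rho$.
\end{proof}

\subsection{Propagation of smallness}

The following three-ball inequality is the main new step. It is important that
the comparison matrix $Q$ has the same norm as the upper bound for $\nabla u$.

\begin{lemma}\label{lem:prop}
Let $u$ be $p$-harmonic with $\abs{\nabla u}\le1$ on $B_{8\Lambda}$. Then for
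every $Q$ with $\abs Q=1$
\[
  \mean{\abs{\nabla u-Q}^2}{B_4}
  \le\Theta\,\mean{\abs{\nabla u-Q}}{B_{1/(4\Lambda)}}^{1/5}.
\]
\end{lemma}

\begin{proof}
Let $0<\tau\le\frac1{16}$ and $\sigma=\tau^{1/4}$. We define
\[
  g=\Big(1-\frac\phi\tau\Big)_+,\qquad
  \chi=\Big(1-\frac{\abs{\nabla u-Q}}\sigma\Big)_+,\qquad f=\chi g.
\]
These functions take values in $[0,1]$. They are locally Lipschitz, because
$u$ is smooth near their supports.

We begin with an energy estimate. Let $\eta\in C_c^\infty(B_{8\Lambda})$ with
$\eta=1$ on $B_{4\Lambda}$ and $\abs{\nabla\eta}\le1$. Test \eqref{eq:super}
with $\eta^2(2\tau-\phi)_+$. Young's inequality and $\phi\ge0$ give
\[
  \frac12\int_{\{\phi<2\tau\}}\eta^2\,b\nabla\phi\cdot\nabla\phi\,dx
  +\frac1{2\Lambda}\int\eta^2(2\tau-\phi)_+\abs{\nabla^2u}^2\,dx
  \le\Theta\tau^2.
\]
Put $U=B_{4\Lambda}\cap\{\phi<\tau\}$. It follows that
$\norm{\nabla^2u}_{L^2(U)}\le\Theta\tau^{1/2}$ and
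\begin{equation}\label{eq:energy}
  \norm{\nabla g}_{L^2(U)}\le\Theta,\qquad
  \norm{\nabla\chi}_{L^2(U)}\le\Theta\,\frac{\tau^{1/2}}\sigma=\Theta\sigma.
\end{equation}
Moreover, $g$ is a subsolution. Indeed, let $\xi\ge0$ be Lipschitz with
compact support. Test \eqref{eq:super} with $\xi\min\{jg,1\}$ and let
$j\to\infty$. We get
\begin{equation}\label{eq:sub}
  \int b\nabla g\cdot\nabla\xi\,dx\le0.
\end{equation}

Now we freeze the coefficients. Let $b_0=b(Q)$ and
$E_r=\{x:xb_0^{-1}x^T<r^2\}$. Then
\begin{equation}\label{eq:ellipsoid}
  B_{r/\sqrt\Lambda}\subset E_r\subset B_{r\sqrt\Lambda}.
\end{equation}
Put $E=E_{\Lambda^{-3/2}/4}$ and $E'=E_{4\sqrt\Lambda}$, so that
$E\subset B_{1/(4\Lambda)}$ and $B_4\subset E'\subset B_{4\Lambda}$. Let
$\zeta$ be the function of $xb_0^{-1}x^T$ that vanishes outside $E'$ and
solves
\[
  -\dv(b_0\nabla\zeta)=\frac{\mathbf 1_E}{\abs E}
  -\frac{\mathbf 1_{E'}}{\abs{E'}}\qquad\text{in }\R^n.
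\]
After the change of variables $x\mapsto xb_0^{-1/2}$ this is the radial
Poisson equation. Its right side has nonnegative integral over every centered
ball and total integral zero. Hence $\zeta$ exists and is radially
nonincreasing in the new variables. In particular $\zeta\ge0$, and
$\norm\zeta_\infty+\norm{\nabla\zeta}_\infty\le\Theta$.

Almost everywhere on $U$ we have
\begin{align*}
  b_0\nabla f\cdot\nabla\zeta
  ={}&b\nabla g\cdot\nabla(\chi\zeta)+\chi(b_0-b)\nabla g\cdot\nabla\zeta\\
  &-\zeta\,b\nabla g\cdot\nabla\chi+g\,b_0\nabla\chi\cdot\nabla\zeta,
\end{align*}
and all terms vanish almost everywhere outside $U$. The first term on the
right has a nonpositive integral by \eqref{eq:sub}. By \eqref{eq:b} we have
$\chi\abs{b-b_0}\le4\Lambda\sigma$. Together with \eqref{eq:energy}, this
bounds the integrals of the other three terms by $\Theta\sigma$. We conclude
that
\begin{equation}\label{eq:mean}
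  \mean{1-f}{E'}-\mean{1-f}E=\int b_0\nabla f\cdot\nabla\zeta\,dx
  \le\Theta\sigma.
\end{equation}

It remains to compare $1-f$ with $\abs{\nabla u-Q}$. By \eqref{eq:phi},
\[
  1-f\le(1-\chi)+(1-g)\le\frac{1+p}\tau\abs{\nabla u-Q}.
\]
Conversely, $\abs{\nabla u-Q}\le\sigma$ where $f>0$, and
$\abs{\nabla u-Q}\le2$ everywhere. Therefore
$\abs{\nabla u-Q}^2\le\sigma^2+4(1-f)$. With
$m=\mean{\abs{\nabla u-Q}}{B_{1/(4\Lambda)}}$, inequality \eqref{eq:mean}
yields
\[
  \mean{\abs{\nabla u-Q}^2}{B_4}\le\Theta\Big(\tau^{1/4}+\frac m\tau\Big).
\]
If $0<m\le\frac1{32}$, take $\tau=m^{4/5}$. If $m=0$, let $\tau\to0$. If
$m>\frac1{32}$, the claim is trivial.
\end{proof}

The exponent $\frac15$ would deteriorate if we simply iterated
Lemma~\ref{lem:prop}. In the next proof we avoid this by recovering the
smallness at every scale from the value of $\phi$ at the center.

\begin{proposition}\label{prop:max}
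There is $\delta=1/\Theta\le\frac14$ with the following property. Let $u$ be
$p$-harmonic with $\abs{\nabla u}\le1$ on $B_R(x_0)$ and
$\abs{\nabla u(x_0)}^p\ge1-\delta$. Then, with $r=R/(8\Lambda)$,
\[
  \abs{\nabla u(y)-\nabla u(y')}\le\Big(\frac{\abs{y-y'}}r\Big)^{1/2}
  \qquad\text{for all }y,y'\in B_{2r}(x_0).
\]
\end{proposition}

\begin{proof}
Let $x_0=0$, $Q_0=\nabla u(0)/\abs{\nabla u(0)}$ and
$\kappa=1/(8\Lambda^2)$. We call a radius $\rho$ \emph{good} if
$\abs{\nabla u-Q_0}\le\kappa$ on $B_\rho$. By \eqref{eq:phi} we have
$\abs{\nabla u(0)-Q_0}\le\delta$. So all small radii are good, provided that
$\delta<\kappa$.

Let $\rho\le r$ be good. We show that $2\rho$ is good. After replacing $u$ by
$u(\rho\,\cdot)/\rho$, we may assume that $\rho=1$ and that
$\abs{\nabla u}\le1$ on $B_{8\Lambda}$.

On $B_1$ we have $\phi\le p\kappa<\frac12$. Moreover,
$\abs{b-b(Q_0)}\le1/(2\Lambda)$ by \eqref{eq:b}, and hence
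$\frac12b(Q_0)\le b\le\frac32b(Q_0)$. After the linear change of variables
that turns $b(Q_0)$ into the identity, \eqref{eq:harnack} applies to $\phi$.
We use it on the ellipsoid $E_{1/\sqrt\Lambda}\subset B_1$, now defined with
$b(Q_0)$. With $s=1/(4\Lambda)$, it follows from \eqref{eq:ellipsoid} that
\begin{equation}\label{eq:small}
  \mean\phi{B_{2s}}\le\Theta\,\phi(0)\le\Theta\delta.
\end{equation}

Let $\eta\in C_c^\infty(B_{2s})$ with $\eta=1$ on $B_s$ and
$\abs{\nabla\eta}\le c/s$. Test \eqref{eq:super} with
$\eta^2(\phi+\epsilon)^{-1/2}$, where $0<\epsilon\le\frac12$. Since
$(\phi+\epsilon)^{-1/2}\ge1$, Young's inequality gives
\[
  \frac1{2\Lambda}\int_{B_s}\abs{\nabla^2u}^2\,dx
  \le2\int(\phi+\epsilon)^{1/2}\,b\nabla\eta\cdot\nabla\eta\,dx.
\]
Let $\epsilon\to0$, and use \eqref{eq:small} and Poincar\'e's inequality. For
$\bar Q=\mean{\nabla u}{B_s}$ we obtain
$\mean{\abs{\nabla u-\bar Q}}{B_s}\le\Theta\delta^{1/4}$. Furthermore,
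\[
  0\le1-\abs{\bar Q}\le\mean\phi{B_s}+\mean{\abs{\nabla u-\bar Q}}{B_s}
  \le\Theta\delta^{1/4}.
\]
The matrix $\bar Q$ is nonzero, since $\abs{\bar Q-Q_0}\le\kappa$. Thus
$Q=\bar Q/\abs{\bar Q}$ satisfies
$\mean{\abs{\nabla u-Q}}{B_s}\le\Theta\delta^{1/4}$.

Lemma~\ref{lem:prop} now gives
$\mean{\abs{\nabla u-Q}^2}{B_4}\le\Theta\delta^{1/20}$. For small $\delta$,
Lemma~\ref{lem:flat} yields
\begin{equation}\label{eq:step}
  \abs{\nabla u(y)-\nabla u(y')}\le\Theta\delta^{1/40}\abs{y-y'}^{1/2}
  \qquad\text{for }y,y'\in B_2.
\end{equation}
None of the factors $\Theta$ depends on $\delta$ or $\rho$. So we can fix
$\delta=1/\Theta$ such that Lemma~\ref{lem:flat} applies, $\delta\le\kappa/2$,
and the factor in \eqref{eq:step} is at most $\kappa/4$. Taking $y'=0$ shows
that the radius $2$ is good.

Starting from $2^{-j}r$ with $j$ large, we find that $r$ is good. The claim
follows from \eqref{eq:step} for $\rho=r$.
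\end{proof}

\subsection{Decay of the oscillation}

We can now run Uhlenbeck's alternative with polynomial constants.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M(\rho)=\sup_{B_\rho}\abs{\nabla u}$. We may assume that $M(R)=1$. Let
$\delta$ be as in Proposition~\ref{prop:max}, and put
\[
  \lambda=\frac1{16\Lambda},\qquad\alpha=\delta\Lambda^{-3},\qquad
  \rho_i=\lambda^iR.
\]
Since $p\log(16\Lambda)\le\Lambda^3$, we have
$\lambda^{\alpha p}\ge e^{-\delta}\ge1-\delta$ and
$\lambda^{-\alpha}\le e^{1/4}\le\frac43$.

Let $j\in\{0,1,\dots,\infty\}$ be the first index with
$M(\rho_{j+1})>\lambda^\alpha M(\rho_j)$. Then
$M(\rho_i)\le(\rho_i/R)^\alpha$ for $i\le j$. If $\rho_{i+1}<r\le\rho_i$ for
some $i\le j$, we get
\[
  \osc_{B_r}\nabla u\le2M(\rho_i)\le2\lambda^{-\alpha}(r/R)^\alpha
  \le3(r/R)^\alpha.
\]

It remains to consider $j<\infty$ and $r\le\rho_{j+1}$. There is a point
$x_0\in B_{\rho_{j+1}}$ with
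$\abs{\nabla u(x_0)}^p\ge(1-\delta)M(\rho_j)^p$. Apply
Proposition~\ref{prop:max} to $u/M(\rho_j)$ on
$B_{\rho_j/2}(x_0)\subset B_{\rho_j}$. Its conclusion holds on
$B_{2\rho_{j+1}}(x_0)$, and this ball contains $B_r$. Since
$\alpha\le\frac12$,
\[
  \osc_{B_r}\nabla u\le M(\rho_j)\Big(\frac{2r}{\rho_{j+1}}\Big)^{1/2}
  \le\sqrt2\,\Big(\frac{\rho_j}R\Big)^\alpha
  \Big(\frac r{\rho_{j+1}}\Big)^\alpha\le3\Big(\frac rR\Big)^\alpha.\qedhere
\]
\end{proof}

\section{Examples with few components}\label{sec:ex}

\subsection{Explicit examples}

We use the following terminology from \cite{BBDS25}.

\begin{definition}
A pair $(n,N)$ is \emph{admissible} if some homogeneous quadratic polynomial
$h:\R^n\to\R^N$ satisfies $\Delta h=0$ and $\abs{h(x)}=\abs x^2$ for all $x$.
The least such $N$ is denoted by $N_{\min}(n)$.
\end{definition}

By (A3), every admissible pair gives a $p$-harmonic map with the homogeneity
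\eqref{eq:gamma}.

\begin{theorem}\label{thm:examples}
Let $q\ge2$ be a power of two and $1\le j\le q$. Then the pair
$\big(2qj,(q-1)(q^2+1)\big)$ is admissible. Moreover,
$N_{\min}(n)\le6n^{3/2}$ for all $n\ge2$.
\end{theorem}

The proof combines two known Fourier identities. The first is the self-duality
of squared expectation values of Pauli operators, see \cite{GNW21}. The second
expresses that the elliptic quadric is a two-weight set, see
\cite{CK86,BKLP07}. We include both computations.

\begin{proof}
Let $e(\lambda)=(-1)^{\operatorname{Tr}\lambda}$, where
$\operatorname{Tr}:\F_q\to\F_2$ is the trace. Choose $\nu\in\F_q$ such that
$X^2+X+\nu$ is irreducible. For $a=(s,t)$ and $a'=(s',t')$ in
$\F_q^2\times\F_q^2$ put
\[
  \mathcal Q(a)=s_1t_1+s_2^2+s_2t_2+\nu t_2^2,\qquad
  [a,a']=s\cdot t'+s'\cdot t.
\]
Then $\mathcal Q(a+a')=\mathcal Q(a)+\mathcal Q(a')+[a,a']$. Let
$Z=\{\mathcal Q=0\}$. For $z:\F_q^2\to\mathbb C$ define
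\[
  m_a(z)=\sum_{\xi\in\F_q^2}e(t\cdot\xi)\,\overline{z(\xi)}\,z(\xi+s),
  \qquad f(a)=\abs{m_a(z)}^2.
\]
We have $f(0)=\abs z^4$. Since $\overline{m_a}=e(s\cdot t)m_a$, each form
$m_a$ is real or purely imaginary.

Expand $f(a)$ as a double sum and sum over $t$ first. This gives
\begin{align}\label{eq:selfdual}
  \sum_ae([a,a'])f(a)
  &=q^2\sum_{s,\xi}e(s\cdot t')\,\overline{z(\xi)}\,z(\xi+s')\,
    z(\xi+s)\,\overline{z(\xi+s+s')}=q^2f(a').
\end{align}
In particular, $\sum_af(a)=q^2\abs z^4$.

The form $s_2^2+s_2t_2+\nu t_2^2$ is the norm of $\F_{q^2}$ over $\F_q$. It
vanishes only at the origin and takes every other value $q+1$ times. Hence
$\sum_ae(\lambda\mathcal Q(a))=q\cdot(-q)$ for $\lambda\ne0$. We also have
\[
  \lambda\mathcal Q(a)+[a,a']
  =\lambda\mathcal Q(a+a'/\lambda)+\mathcal Q(a')/\lambda.
\]
With $\mathbf 1_Z=q^{-1}\sum_\lambda e(\lambda\mathcal Q)$ it follows that
\begin{equation}\label{eq:quadric}
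  \sum_{a\in Z}e([a,a'])=q^3\,\mathbf 1_{\{0\}}(a')-q^2\,\mathbf 1_Z(a')+q.
\end{equation}
For $a'=0$ this gives $\#(Z\setminus\{0\})=(q-1)(q^2+1)$. Combining
\eqref{eq:selfdual} and \eqref{eq:quadric}, we find
\[
  \sum_{a\in Z}f(a)=qf(0)-\sum_{a\in Z}f(a)+\frac1q\sum_af(a)
  =2q\abs z^4-\sum_{a\in Z}f(a).
\]
So $\sum_{a\in Z\setminus\{0\}}f(a)=(q-1)\abs z^4$. Therefore the real map
\begin{equation}\label{eq:h}
  h(z)=\frac1{\sqrt{q-1}}
  \big(\operatorname{Re}m_a(z)+\operatorname{Im}m_a(z)\big)_{a\in Z\setminus\{0\}}
\end{equation}
satisfies $\abs{h(z)}=\abs z^2$.

Fix $U\subset\F_q$ with $j$ elements and restrict $h$ to the functions $z$
supported in $\F_q\times U$. This space has real dimension $2qj$. If $s\ne0$,
then $m_a$ contains no term $\abs{z(\xi)}^2$ and is harmonic. If $s=0$ and
$a\in Z\setminus\{0\}$, then $t_2=0$ and $t_1\ne0$. In this case
$\Delta m_a=4j\sum_{\xi_1\in\F_q}e(t_1\xi_1)=0$. This proves the first claim.

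For the second claim we add variables one at a time, as in the treatment of
odd dimensions in \cite{BBDS25}. If $h$ shows that $(d,N)$ is admissible, then
\[
  (x,y)\mapsto\Big(\sqrt{1-d^{-2}}\;h(x),\ \ \frac{\abs x^2}d-y^2,\ \
  \sqrt{2+2/d}\;yx\Big),\qquad x\in\R^d,\ y\in\R,
\]
shows that $(d+1,N+d+1)$ is admissible. Starting from $(2,2)$, we get
$N_{\min}(n)\le n^2$. This is sufficient for $n\le8$.

For $n>8$ let $q$ be the smallest power of two with $2q^2\ge n$. Then $q\ge4$
and $2q\le q^2/2<n$. Start from $j=\lfloor n/(2q)\rfloor$ and add fewer than
$2q$ variables. Since $q<\sqrt{2n}$, we obtain
$N_{\min}(n)\le q^3+2qn\le4\sqrt2\,n^{3/2}$.
\end{proof}

\subsection{Analysis of the examples}

For $j=q$ the map \eqref{eq:h} is defined on $\mathbb C^d$ with $d=q^2$. It
satisfies $h(iz)=h(z)$ and has fewer than $d^{3/2}$ components. Among maps
with this symmetry it is asymptotically optimal, including the constant. The
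proof is a matrix version of the counting bound for $m$-ovoids in
\cite{BKLP07}.

\begin{theorem}\label{thm:lower}
Let $h:\mathbb C^d\to\R^N$ be a harmonic quadratic form with
$\abs{h(z)}=\abs z^2$ and $h(iz)=h(z)$ for all $z$. Then
\[
  N\ge\Big(\frac{d^2-d^{3/2}}{d+2}\Big)^{3/2}=(1-o(1))\,d^{3/2}.
\]
\end{theorem}

\begin{proof}
We may assume that $N\le d^{3/2}$. Writing $z$ as a column, we have
$h_j(z)=z^*H_jz$ with traceless Hermitian matrices $H_j$. On Hermitian
matrices define
\[
  \Phi(X)=\sum_jH_jXH_j,\qquad\Gamma(X)=\sum_j\tr(H_jX)H_j.
\]
Taking the complex Hessian of $\sum_jh_j^2=\abs z^4$ gives
\[
  \Phi(X)+\Gamma(X)=X+\tr(X)I
\]
for $X=zz^*$, and hence for all $X$. Thus $\Phi(I)=(d+1)I$, and
$\Phi=\mathrm{id}-\Gamma$ on traceless matrices.

Let $\lambda_1,\dots,\lambda_{d^2-1}\ge0$ be the eigenvalues of $\Gamma$ on
traceless matrices. At most $N$ of them are nonzero, and
\[
  \sum_i\lambda_i=\sum_j\tr H_j^2=\tr\Phi(I)=d(d+1).
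\]
Computing the trace of $\Phi^3$ in two ways gives
\[
  (d+1)^3+\sum_i(1-\lambda_i)^3=\sum_{j,k,l}\abs{\tr(H_jH_kH_l)}^2\ge0.
\]
Therefore $\sum_i(\lambda_i-1)_+^3\le(d+1)^3+d^2\le(d+2)^3$. By H\"older's
inequality,
\[
  d^2-d^{3/2}\le d(d+1)-N\le\sum_i(\lambda_i-1)_+\le N^{2/3}(d+2).\qedhere
\]
\end{proof}

We do not know whether $N_{\min}(n)$ is of order $n^{3/2}$ without the
symmetry assumption.

\end{document}
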